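\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\inte}{Int}

\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\newtheorem*{cor0}{Corollary}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}

\title{Exceptional minimal sets for smooth surface diffeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented surface of positive genus carries a $C^\infty$ diffeomorphism with a minimal set that is locally the product of a Cantor set and an interval, and whose complement is a disk. Thus the Denjoy--Schwartz theorem fails for diffeomorphisms, and the type 1 minimal sets of Passeggi and Xavier occur in class $C^\infty$.

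The proof shows that certain Denjoy homeomorphisms become $C^\infty$ smoothable after taking the product with a rotation. The same method raises Harrison's semi-stable Denjoy circle from class $C^{3-\varepsilon}$ to class $C^\infty$.
\end{abstract}

\section{Introduction.}

In \cite{PX}, A. Passeggi and J. Xavier sorted the minimal sets of homeomorphisms of closed hyperbolic surfaces into three types, building on the toral results of \cite{Kw,JKP}. For circle maps and for surface flows, the topological classification is only the first half of the theory. The second half says that smoothness removes the exceptional case. By Denjoy \cite{De}, a $C^2$ circle diffeomorphism has no minimal Cantor set. By Schwartz \cite{Sc}, a minimal set of a $C^2$ flow on a closed surface is a fixed point, a closed orbit or a torus.

In this article we ask whether the classification of \cite{PX} has such a second half. Its exceptional cases are the minimal continua that do not fit in an annulus. The examples given there come from flows, and these flows cannot be $C^2$ by Schwartz's theorem. We show that the time-one map of such a flow can nevertheless be $C^\infty$.

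We first fix the terminology. Write $\T=\R/\Z$ and $R_\alpha(y)=y+\alpha$. A \emph{Denjoy homeomorphism} is an orientation preserving homeomorphism $g$ of $\T$ with irrational rotation number $\rho(g)$ whose minimal set is a Cantor set. The suspension of this Cantor set is a \emph{Denjoy continuum}. A minimal set of a surface flow is \emph{exceptional} if it is locally the product of a Cantor set and an orbit arc.

Following \cite{PX}, a minimal set of a homeomorphism is of
\begin{itemize}
\item type 1 if all its complementary components are disks;
\item type 2 if some complementary component carries a non-trivial proper subgroup of the fundamental group. The subcases (2i) and (2ii) correspond to annular and non-annular connected components of the minimal set;
\item type 3 if it is an extension of a periodic orbit or of a Cantor set.
\end{itemize}

The main result is the following.

\begin{teoA}
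Let $S$ be a closed oriented surface of genus $n\geq1$, and let $1\leq m\leq n$. There are a continuous flow $(\varphi_s)$ on $S$ and a compact set $\M\subset S$ such that:
\begin{itemize}
\item[(1)] $f=\varphi_1$ is a $C^\infty$ diffeomorphism;
\item[(2)] $\M$ is a minimal set of $f$ and an exceptional minimal set of the flow;
\item[(3)] $S\setminus\M$ is homeomorphic to a closed surface of genus $n-m$ with one puncture.
\end{itemize}
\end{teoA}

For $m=n$ the set $\M$ is of type 1, and for $m<n$ it is of type (2ii). Smooth examples of types (2i) and 3 are classical, see for instance \cite{Han}. Hence smoothness rules out no case of the classification. By contrast, the absence of wandering points does rule out types 1 and (2ii) on hyperbolic surfaces \cite{Ko,PX}.

Theorem A is deduced from a smoothing theorem.

\begin{teoB}
There are a Denjoy homeomorphism $g$ and a number $\alpha$, with $1,\rho(g),\alpha$ rationally independent, such that $g\times R_\alpha$ is topologically conjugate to a $C^\infty$ diffeomorphism of $\T^2$. There is also a Denjoy homeomorphism $g$ such that $g\times\id$ is topologically conjugate to a $C^\infty$ diffeomorphism. In both cases $\rho(g)$ can be taken in any given open interval.
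\end{teoB}

The closest earlier constructions that we know on the torus are those of McSwiggen \cite{Mc}, which are of class $C^{3-\varepsilon}$ and have wandering disks; see also \cite{NS}. In Theorem B the conjugacy class is known exactly, and this is what lets us pass to higher genus.

In the annulus, Hall \cite{Hall} obtained an attracting Denjoy circle of a $C^\infty$ map. Harrison \cite{Har} obtained a semi-stable one in class $C^{3-\varepsilon}$, which is the main ingredient of her counterexample to the Seifert conjecture. We remove the bound on the regularity.

\begin{teoC}
There is a $C^\infty$ diffeomorphism $f$ of $\T\times\R$ with an invariant essential Jordan curve $\Gamma$ such that $f|_\Gamma$ is conjugate to a Denjoy homeomorphism and:
\begin{itemize}
\item orbits below $\Gamma$ go from the lower end of the annulus to $\Gamma$;
\item orbits above $\Gamma$ go from $\Gamma$ to the upper end.
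\end{itemize}
\end{teoC}

As a consequence, the $C^1$ construction of Schweitzer \cite{Sw} has a $C^\infty$ version. The $C^\infty$ aperiodic flows of K. Kuperberg \cite{Ku} rest on a different idea.

\begin{cor0}
The sphere $S^3$ carries a $C^\infty$ flow which has exactly four minimal sets, all of them Denjoy continua.
\end{cor0}

The proofs use approximation by conjugation \cite{AK}. A circle diffeomorphism with an interval of periodic points can have a wandering interval. A $C^2$-small perturbation that removes the periodic points has bounded distortion, and this is why the wandering interval cannot be kept forever. With one more dimension, orbits can cross the periodic region with any prescribed distortion, at an arbitrarily small $C^\infty$ cost.

This flexibility was discovered by Berger, Gourmelon and Helfter \cite{BGH}. Proposition \ref{real} below is a variant of their theorem, and the amplification and Lie algebra arguments in its proof are their ideas. We include a proof because we need to control supports. That control, through Proposition \ref{transit}, makes our conjugacies $C^0$-small, so that they converge to a homeomorphism.

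The rotation numbers we obtain are extremely well approximated by rationals, and our maps are not analytic. We leave open the following question.

\medskip
\textit{Does a Denjoy--Schwartz theorem hold for analytic diffeomorphisms, or for $C^\infty$ diffeomorphisms and Denjoy continua of Diophantine rotation number?}
\medskip

Sections \ref{gates} and \ref{passages} contain the two-dimensional perturbation, and Section \ref{circle} the one-dimensional one. Theorems A and B are proved in Section \ref{proofAB}. Theorem C and its corollary are proved in Section \ref{semi}.

\section{Gates.}\label{gates}

From now on smooth means $C^\infty$. We put $\|v\|=\sum_r2^{-r}\min(1,\|v\|_{C^r})$, with uniform norms.

Let $t(\xi,y)=(\xi+1,y)$. Denote by $\D$ the group of smooth diffeomorphisms of $\R^2$ that commute with $t$ and are the identity for $|y|\geq1$.

A \emph{speed} is a bounded smooth function $u:\R\to(0,\infty)$. A \emph{time chart} of $u$ is a diffeomorphism $\kappa(\xi,y)=(x(\xi),y)$ of $\R^2$, where $x(\xi)$ solves $x'=u(x)$. Then $t_u=\kappa t\kappa^{-1}$ is the time-one map of $u(x)\partial_x$.

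Let $E$ be a compact interval. A \emph{gate} in $E$ with \emph{output} $\Phi\in\D$ consists of a speed $u$, a time chart $\kappa$ and a smooth diffeomorphism $h$ of $\R^2$ such that:
\begin{itemize}
\item[(i)] $h=\id$ for $|y|\geq1$ and for $\xi$ near $-\infty$, and $h=\Phi$ for $\xi$ near $+\infty$;
\item[(ii)] the map $f=\kappa h\,t\,h^{-1}\kappa^{-1}$ equals $t_u$ when $x$ is outside some compact subinterval of $\inte E$.
\end{itemize}
The \emph{size} of the gate is $\|u\|+\|f-\id\|$. We call $\Phi$ \emph{realizable} if it is the output of gates of arbitrarily small size. An affine change of $x$ shows that this notion does not depend on $E$.

The goal of this section is:

\begin{prop}\label{real}
Let $\Phi(\xi,y)=(\xi+\psi(\xi,y),y)$ belong to $\D$, with $\psi=0$ for $|y|$ near $1$. Then $\Phi$ is realizable.
\end{prop}

We begin by placing gates one after another.

\begin{lema}\label{glue}
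Fix compact intervals $E_1<\dots<E_l$ with disjoint closed neighborhoods $E_i'\subset\inte E$. Consider gates $(u_i,\kappa_i,h_i)$ in $E_i$ with outputs $\Phi_i$, a speed $u$ equal to $u_i$ on $E_i'$, and any time chart $\kappa$ of $u$. If $\|u\|$ and the sizes of the gates are small, there is a gate $(u,\kappa,h)$ in $E$ with output $\Phi_l\cdots\Phi_1$. Its size tends to zero with $\|u\|$ and the given sizes. Moreover, $h$ is a product of conjugates of the $h_i$ by powers of $t$.
\end{lema}

\begin{proof}
Over $E_i'$ the charts $\kappa$ and $\kappa_i$ differ by a translation in $\xi$. Shifting $\kappa_i$ by an integer, and conjugating $h_i$ by the same power of $t$, changes neither the map $f_i$ of the gate nor its output. Shifting $\kappa_i$ by $s\in[0,1]$, and keeping $h_i$, conjugates $f_i$ by the time-$s$ map of $u_i\partial_x$, which is close to the identity. So, after enlarging $E_i$ slightly, we may assume that $\kappa=\kappa_i$ over $E_i'$.

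Now $h_ith_i^{-1}=t$ outside the vertical strip that corresponds to $E_i$. To the left of this strip $h_i=\id$, because $h_i=(h_ith_i^{-1})^Nh_it^{-N}$ for every $N$. Put $h=h_l\cdots h_1$. It follows that $hth^{-1}$ equals $h_ith_i^{-1}$ on the $i$-th strip and $t$ off the strips. Hence the map of the new gate is $f_i$ over $E_i$ and $t_u$ elsewhere.
\end{proof}

\begin{lema}\label{closed}
Suppose that $\Phi=A_nB_nC_n$ for all $n$, where $A_n$ and $C_n$ are realizable and $B_n\to\id$ in $\D$. Then $\Phi$ is realizable. In particular, the realizable maps form a closed semigroup.
\end{lema}

\begin{proof}
Fix a small constant speed $\sigma$. Let $\chi(\xi)$ go from $0$ to $1$ over the middle third of $E$. If $B\in\D$ is close to the identity, then $h=\id+\chi(\xi)(B-\id)$ defines a gate with output $B$. The map of this gate tends to $t_\sigma$ as $B\to\id$. Letting $\sigma$ tend to zero slowly, we obtain gates with outputs $B_n$ whose sizes tend to zero.

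Choose gates of size at most $1/n$ for $C_n$ and $A_n$, in fixed intervals to the left and to the right of $E$. Combine the three speeds with a fixed partition of unity, and apply Lemma \ref{glue}.

For the last assertion, note that $\id$ is realizable. Products correspond to $B_n=\id$. If $\Phi_n\to\Phi$, write $\Phi=\Phi_n(\Phi_n^{-1}\Phi)\,\id$.
\end{proof}

\begin{lema}\label{slow}
The elements of $\D$ of the forms $(\xi,F(y))$ and $(\xi+\nu(y),y)$ are realizable.
\end{lema}

\begin{proof}
Take the constant speed $\sigma$ and the chart $x=\sigma\xi$. Fix $\chi(x)$ going from $0$ to $1$ inside $\inte E$, and put $F_s=(1-s)\id+sF$. In the coordinates $(x,y)$, let $h$ be respectively
$$(x,F_{\chi(x)}(y))\qquad\text{and}\qquad(x+\sigma\chi(x)\nu(y),y).$$
In the first case $f(x,y)=(x+\sigma,F_{\chi(x+\sigma)}F_{\chi(x)}^{-1}(y))$, which tends to $\id$ as $\sigma\to0$. In the second case $h$ itself tends to $\id$, and so does $f$.
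\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Consider smooth vector fields that are $1$-periodic in $\xi$ and vanish for $|y|\geq1$. Let $\mathfrak p$ be the set of those $Z$ for which $\exp(sZ)$ is realizable for every $s\in\R$.

We use two standard product formulas, both valid in the $C^\infty$ topology. The maps $(\exp(Z/n)\exp(Z'/n))^n$ converge to $\exp(Z+Z')$. The time-ordered products of the maps $\exp(Z_{j/n}/n)$ converge to the time-one map of a time-dependent field $Z_s$. By the first formula and Lemma \ref{closed}, $\mathfrak p$ is a closed vector space. It is invariant under the maps of Lemma \ref{slow}, since their inverses are realizable too.

\emph{Vertical fields.} Let $w(y)$ be smooth, positive on $(-1,1)$ and zero elsewhere. Take a smooth $\beta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $n\geq3$ put
$$w_n(y)=\Big(\tfrac1n+\big(1-\tfrac1n\big)\beta\big(n(1-|y|)\big)\Big)w(y).$$
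Since $w$ is flat at $\pm1$, we have $w_n\to0$ in $C^\infty$. Also $w_n>0$ on $(-1,1)$, and $w_n=w$ near $\pm1$.

Define $F_n$ on $(-1,1)$ by $F_n(\exp(sw\partial_y)(0))=\exp(sw_n\partial_y)(0)$, and by the identity elsewhere. Near each of $\pm1$ it coincides with a map of the flow of $w\partial_y$. So $F_n$ is a smooth diffeomorphism, and it sends $w\partial_y$ to $w_n\partial_y$. For every smooth periodic $\phi$ we get
$$\exp\big(s\,\phi(\xi)w\,\partial_y\big)=(\id\times F_n)^{-1}\exp\big(s\,\phi(\xi)w_n\partial_y\big)(\id\times F_n).$$
The middle factor tends to $\id$. By Lemmas \ref{closed} and \ref{slow}, $\phi(\xi)w(y)\partial_y\in\mathfrak p$.

Any smooth function with compact support in $(-1,1)$ is a difference of two such functions $w$. Expanding in Fourier series in $\xi$, we conclude that $\mathfrak p$ contains every field $a(\xi,y)\partial_y$ that vanishes for $|y|$ near $1$.

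\emph{Horizontal fields.} Given such an $a$, choose $\nu$ supported in $[-1,1]$ with $\nu(y)=y$ near the support of $a$. The map $(\xi+\nu(y),y)$ sends $a\,\partial_y$ to $a(\xi-y,y)(\partial_\xi+\partial_y)$. Subtracting a vertical field, we see that $\mathfrak p$ contains every field $b(\xi,y)\partial_\xi$ that vanishes for $|y|$ near $1$.

The isotopy $(\xi+s\psi,y)$ is generated by a time-dependent field of this last kind. The second product formula and Lemma \ref{closed} finish the proof.
\end{proof}

\section{Passages with prescribed transit.}\label{passages}

A \emph{$\sigma$-passage} in $E$ is a smooth diffeomorphism $c>\id$ of $\R$ such that $c(x)=x+\sigma$ outside a compact subinterval of $\inte E$. Its \emph{transit map} is the diffeomorphism of $\R/\sigma\Z$ that sends the class of a point $x$ to the left of $E$ to the class of $c^N(x)$, for $N$ large. A map is \emph{fibered} if it preserves the coordinate $y$.

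\begin{prop}\label{transit}
Fix $E$, an integer $Q\geq1$, and $\eta,\delta>0$. For every sufficiently small $\sigma>0$ and every smooth orientation preserving diffeomorphism $P$ of $\R/\sigma\Z$, the following hold.
\begin{itemize}
\item[(a)] There are a $\sigma$-passage $c$ in $E$ with transit map $P$, and a smooth diffeomorphism $k$ of $\R\times\T$, with $\|k(c\times\id)k^{-1}-\id\|<\delta$. The map $k$ is supported in $E\times\T$, commutes with $\id\times R_{1/Q}$, and changes $y$ by at most $2/Q$.
\item[(b)] There are a $\sigma$-passage $c$ in $E$ with transit map $P$, and smooth diffeomorphisms $C,k$ of $\R^2$, with $\|kCk^{-1}-\id\|<\delta$. The map $k$ is supported in $E\times[-\eta,\eta]$. The map $C$ is fibered, equals $c\times\id$ near $y=0$, equals $(x+\sigma,y)$ outside $E\times\R$, and has a first coordinate independent of $y$ for $|y|\geq\eta$.
\end{itemize}
\end{prop}

\begin{proof}
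Let $\Psi(\xi)=\xi+\psi(\xi)$ be the lift of $\xi\mapsto P(\sigma\xi)/\sigma$ with $0\leq\Psi(0)<1$. Then $|\psi|<2$.

(a) Rescale $y$ so that $R_{1/Q}$ becomes the translation by $2$, and work with maps of $\R^2$ that commute with this translation. Take a smooth $2$-periodic $\lambda:\R\to[0,1]$, equal to $1$ near the even integers and to $0$ near the odd ones. Put
$$\Phi_1(\xi,y)=(\xi+\lambda(y)\psi(\xi),y),\qquad\Phi_2=(\Psi\times\id)\Phi_1^{-1}.$$
Both maps are fibered. The first is the identity near the lines where $y$ is odd, and the second near the lines where $y$ is even. So each is the periodic repetition of a map to which Proposition \ref{real} applies, after a vertical shift in the case of $\Phi_2$.

Fix intervals $E_1<E_2<E_3$ in $\inte E$, independently of $\sigma$ and $P$. Take gates of very small size for $\Phi_1$ in $E_1$ and for $\Phi_2$ in $E_2$, and repeat them periodically in $y$. Using a fixed partition of unity, choose a speed $u$ that equals their speeds near $E_1$ and $E_2$, and equals $\sigma$ on $E_3$ and outside a compact subinterval of $\inte E$. Let $\kappa$ be the time chart with $\xi=x/\sigma$ to the left of $E$.

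To the right of $E$ we have $\xi=x/\sigma+N$ for some real $N$. Multiply $u$ by $1-s\chi$, where $\chi$ is a fixed bump function in $E_3$ with values in $[0,1]$ and $0\leq s\leq1/2$. For small $\sigma$, the number $N$ then varies continuously over an interval of length greater than $1$. So we may assume that $N\in\Z$.

The proof of Lemma \ref{glue} applies unchanged to periodic gates. It gives a diffeomorphism $h$, equal to $\id$ near $\xi=-\infty$ and to $\Psi\times\id$ near $\xi=+\infty$. The map $f=\kappa hth^{-1}\kappa^{-1}$ equals $(x+\sigma,y)$ outside $E\times\R$. It is as close to $\id$ as we wish when $\sigma$ is small. The bound on $\sigma$ does not depend on $P$, because the two gates can be taken arbitrarily small. Each of the two factors of $h$ preserves a family of horizontal strips of height $2$ that fill the plane. Hence $h$ changes $y$ by at most $4$.

The middle third of $E$ corresponds to a long interval of values of $\xi$. So there is a diffeomorphism $\mu$ of $\R$ equal to $\id$ to the left of this interval and to $\Psi$ to its right. Define $c$ and $k$ by
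$$c\times\id=\kappa(\mu\times\id)\,t\,(\mu\times\id)^{-1}\kappa^{-1},\qquad k=\kappa h(\mu\times\id)^{-1}\kappa^{-1}.$$
Then $c$ is a $\sigma$-passage in $E$. Its transit map is $P$, since $N\in\Z$. Moreover $k(c\times\id)k^{-1}=f$, and $k=\id$ for large $|x|$. Both $f$ and $c\times\id$ equal $(x+\sigma,y)$ outside $E\times\R$. Following orbits backward on the left and forward on the right, we get $k=\id$ outside $E\times\R$. Returning to the original scale of $y$ gives (a).

(b) Rescale $y$ so that $\eta=1$. Take $\lambda$ with compact support in $(-1,1)$ and equal to $1$ near $0$. Repeat the argument with the single gate for $\Phi_1$. Replace $\mu\times\id$ by the fibered diffeomorphism
$$\widehat\mu(\xi,y)=\big((1-\lambda(y))\xi+\lambda(y)\mu(\xi),\,y\big),$$
which equals $\id$ near $\xi=-\infty$ and $\Phi_1$ near $\xi=+\infty$. Put $C=\kappa\widehat\mu t\widehat\mu^{-1}\kappa^{-1}$ and $k=\kappa h\widehat\mu^{-1}\kappa^{-1}$. Both $h$ and $\widehat\mu$ are the identity for $|y|\geq1$, so all the stated properties hold.
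\end{proof}

\section{Keeping an interval wandering.}\label{circle}

Let $I\subset\T$ be a closed interval. A smooth orientation preserving diffeomorphism $g$ of $\T$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] the intervals $g^j(I)$, $j\in\Z$, are pairwise disjoint;
\item[(ii)] the periodic points of $g$ form $q$ disjoint non-degenerate closed intervals $J,g(J),\dots,g^{q-1}(J)$, with $g^q=\id$ on $J$.
\end{itemize}

Admissible maps exist with any rotation number $p/q$. Take a diffeomorphism commuting with $R_{1/q}$ whose fixed set is the $R_{1/q}$-orbit of a short interval, compose it with $R_{p/q}$, and let $I$ be a short interval of non-periodic points.

Let $g$ be admissible. It permutes cyclically the $q$ arcs of non-periodic points, so $g^q$ moves all these points in the same direction. Orient the coordinate $x$ so that this direction is positive. Choose an open interval $J^+\supset J$, disjoint from $I$ and from $g^j(J)$ for $0<j<q$. Let $c_\sigma$ be the time-$\sigma$ map of a fixed non-negative vector field that is supported in $J^+$ and equals $\partial_x$ on $J$.

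Let $E\subset\inte J$ be a compact interval, and let $\sigma$ be small. A $\sigma$-passage $c$ in $E$ extends by $c_\sigma$ to a diffeomorphism of $\T$, still denoted by $c$.

\begin{lema}\label{onedim}
Let $g$ be admissible and $\varepsilon>0$. If $E$ is short enough, then for every small $\sigma$ there is a smooth orientation preserving diffeomorphism $P$ of $\R/\sigma\Z$ with the following property. For every $\sigma$-passage $c$ in $E$ with transit map $P$, the map $g'=g\circ c$ is admissible, $\rho(g')\neq\rho(g)$, and the $g'$-orbit of $I$ meets every arc of length $\varepsilon$.
\end{lema}

\begin{proof}
Write $E=[e_0,e_1]$, $\Delta_-=[e_0-\sigma,e_0)$ and $\Delta_+=(e_1,e_1+\sigma]$. Identify each of $\Delta_\pm$ with $\R/\sigma\Z$. For the moment let $c$ be any $\sigma$-passage in $E$. If $x$ and $c(x)$ lie in $J$, then $g'^q(x)=c(x)$.

\emph{The return map.} Take lifts such that $\tilde g^q-p\geq\id$, with equality exactly at the periodic points. We have $c\geq\id$, and $c>\id$ on $J$. Every periodic orbit of $g$ meets $J$, so monotonicity gives $\tilde g'^q-p>\id$ everywhere. Thus $\rho(g')\neq\rho(g)$. Each lift of $\Delta_-$ is a fundamental interval of $\tilde g'^q-p$. Hence every $g'$-orbit visits $\Delta_-$ infinitely often in both directions of time.

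After a visit to $\Delta_-$, an orbit crosses $E$ under the iterates of $g'^q=c$ and reaches $\Delta_+$. Every visit to $E\cup\Delta_+$ arises in this way. So the visits to $\Delta_-$ and $\Delta_+$ alternate, and the map from $\Delta_-$ to $\Delta_+$ is the transit map of $c$.

Call \emph{excursion} a piece of orbit that starts in $\Delta_+$ and ends just before the next visit to $\Delta_-$. Excursions avoid $E$, so they do not depend on $c$. They define an orientation preserving bijection $O:\Delta_+\to\Delta_-$. Locally $O$ is an iterate of $g\circ c_\sigma$, and the ambiguity at the endpoints of $\Delta_\pm$ is a translation by $\sigma$. Therefore $O$ is a smooth diffeomorphism of $\R/\sigma\Z$. If $c$ has transit map $P$, the first return map of $g'$ to $\Delta_+$ is $P\circ O$.

Let $\Omega$ be the complement of the $g$-orbit of $[e_0-\sigma,e_1+\sigma]$. Every point of $\Omega$ lies on an excursion. The starting point of this excursion defines a local diffeomorphism $\pi:\Omega\to\R/\sigma\Z$, independent of $c$. Note that $I\subset\Omega$.

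\emph{The map $\pi$ is injective on $I$.} The complement of the $g$-orbit of $E$ consists of $q$ arcs, permuted cyclically by $g$. An excursion stays in these arcs, and $c$ moves each of its points forward, or not at all, within the same arc. So the excursion visits the arc containing $I$ exactly every $q$ steps. If one visit is at $x$, the next one is at $g^q(x)$ or beyond. Since $g^q(I)$ lies strictly beyond $I$, an excursion meets $I$ at most once. Hence $I_*=\pi(I)$ is a closed arc.

\emph{The choice of $P$.} If $E$ and $\sigma$ are small, there are finitely many open arcs $B_i\subset\Omega$ such that every arc of length $\varepsilon$ contains one of them. In $\R/\sigma\Z$ choose a closed arc $J_*$ that avoids $I_*$ and the class of $e_1$, and contains no $\pi(B_i)$. In the complement of $J_*$ choose finitely many disjoint closed arcs, listed in increasing order, such that each $\pi(B_i)$ meets one of them. We require that $I_*$ be on the list, and not be its last member.

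There is a smooth diffeomorphism $G$ of $\R/\sigma\Z$ whose fixed set is $J_*$, which moves all other points forward, and which sends each listed arc but the last onto the next one. Put $P=G\circ O^{-1}$. Then the first return map of $g'$ to $\Delta_+$ is $G$.

The $G$-iterates of $I_*$ are pairwise disjoint. Together with the injectivity of $\pi$ on $I$, this gives (i). These iterates meet every $\pi(B_i)$, so the orbit of $I$ meets every $B_i$. Finally, the periodic orbits of $g'$ are those through the interval of $\Delta_+$ that corresponds to $J_*$. They all have the same period, which is their first return time to $\Delta_+$. This gives (ii).
\end{proof}

\section{Proof of Theorem A and Theorem B.}\label{proofAB}

The two previous sections combine into the inductive step.

\begin{prop}\label{step}
Let $g$ be admissible, $\alpha$ rational, $\varepsilon>0$, and $\mathcal N$ a $C^\infty$ neighborhood of $g\times R_\alpha$. There are an admissible $g'$ and a smooth diffeomorphism $K$ of $\T^2$ such that:
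\begin{enumerate}
\item $g'$ is $\varepsilon$-close to $g$ in $C^0$, $\rho(g')\neq\rho(g)$, and the $g'$-orbit of $I$ meets every arc of length $\varepsilon$;
\item $K$ is $\varepsilon$-close to $\id$ in $C^0$, and $K=\id$ on $I\times\T$;
\item $K(g'\times R_\alpha)K^{-1}\in\mathcal N$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $E\subset\inte J$ very short, then a large $Q$ with $Q\alpha\in\Z$, then a small $\delta$, and then a small $\sigma$. Take $P$ from Lemma \ref{onedim}, and $c,k$ from Proposition \ref{transit}(a). Put $g'=g\circ c$. Since $c$ moves points by at most $|E|+\sigma$, item 1 holds.

Define $K=(g^j\times\id)\,k\,(g^j\times\id)^{-1}$ on $g^j(E)\times\T$ for $0\leq j<q$, and $K=\id$ elsewhere. It moves $x$ within the short intervals $g^j(E)$, which miss $I$, and it moves $y$ by at most $2/Q$. This gives item 2.

The map $K$ commutes with $g\times\id$, because $g^q=\id$ on $E$. It also commutes with $\id\times R_\alpha$. Therefore
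$$K(g'\times R_\alpha)K^{-1}=(g\times R_\alpha)\circ K(c\times\id)K^{-1}.$$
The last factor equals $k(c\times\id)k^{-1}$ on a fixed neighborhood of $E\times\T$, and $c_\sigma\times\id$ outside a smaller one. It is $C^\infty$-close to the identity when $\delta$ and $\sigma$ are small. This gives item 3.
\end{proof}

\begin{proof}[Proof of Theorem B]
Start with an admissible $g_0$ whose rotation number lies in the given interval, a rational $\alpha_0\in(0,1)$, and $H_0=\id$. Enumerate the non-trivial integer relations $a_0+a_1\rho+a_2\alpha=0$, and a countable basis of open arcs of $\T$.

Suppose that an admissible $g_n$, a rational $\alpha_n$ and a smooth diffeomorphism $H_n$ are given, and put
$$f_n=H_n(g_n\times R_{\alpha_n})H_n^{-1}.$$
Apply Proposition \ref{step}, and set $g_{n+1}=g'$ and $H_{n+1}=H_nK$. Then choose a rational $\alpha_{n+1}$ very close to $\alpha_n$. In this way $g_{n+1}$ and $H_{n+1}$ are as close as we wish to $g_n$ and $H_n$ in $C^0$, and $f_{n+1}$ is as close as we wish to $f_n$ in $C^\infty$.

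We can also ensure two further conditions. First, the $g_{n+1}$-orbit of $I$ meets the $n$-th arc. Second, $(\rho(g_{n+1}),\alpha_{n+1})$ violates the $n$-th relation. If $a_2\neq0$, this follows from the choice of $\alpha_{n+1}$. If $a_2=0$, it follows because $\rho(g_{n+1})$ is different from, and arbitrarily close to, $\rho(g_n)$.

These conditions are open in the $C^0$ topology. Choose the successive changes so small that each condition persists in the limit, and that the sequences are Cauchy for complete metrics on the groups involved. We obtain homeomorphisms $g=\lim g_n$ and $H=\lim H_n$, a number $\alpha=\lim\alpha_n\in(0,1)$, and a smooth diffeomorphism
$$f=\lim f_n=H(g\times R_\alpha)H^{-1}.$$
The numbers $1,\rho(g),\alpha$ are rationally independent, and $H=\id$ on $I\times\T$.

The $g$-iterates of $\inte I$ are pairwise disjoint, since an intersection would persist for $g_n$ with $n$ large. So $\inte I$ contains no recurrent point, and $g$ is a Denjoy homeomorphism. Let $\Sigma$ be its minimal set. The orbit of $I$ is dense, so the components of $\T\setminus\Sigma$ are exactly the intervals $g^j(\inte I)$.

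For $g\times\id$, keep $\alpha_n=0$ and use only the relations with $a_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $g,\alpha,H$ be as just constructed, with $1,\rho(g),\alpha$ independent. The restriction of $g\times R_\alpha$ to $\Sigma\times\T$ is minimal. Indeed, it factors onto a minimal translation, and the points that are alone in their fibers are dense.

\emph{The torus.} Pull back the smooth structure of $\T^2$ by $H$, and lift it to $\R^2$. For this structure the commuting maps
$$A(x,y)=(x+1,y),\qquad B(x,y)=(x,y+1),\qquad F(x,y)=(\tilde g(x),y+\alpha)$$
are smooth diffeomorphisms. The structure is the standard one on $\inte\tilde I\times\R$, where $\tilde I$ is a lift of $I$.

The group generated by $A$ and $F$ acts freely and properly discontinuously. The quotient $N$ is the mapping torus of $g$, now endowed with a smooth structure. The vertical flow $(x,y+s)$ descends to a continuous flow on $N$. Its time-one map is induced by $B$, so it is smooth.

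Let $\Lambda\subset N$ be the image of $\tilde\Sigma\times\R$. It is an exceptional minimal set of the flow. It is also minimal for the time-one map. Indeed, this amounts to the minimality of $\langle A,B,F\rangle$ on $\tilde\Sigma\times\R$, which is the minimality of $g\times R_\alpha$ on $\Sigma\times\T$.

The complement $U=N\setminus\Lambda$ is a diffeomorphic copy of $\inte\tilde I\times\R$. So it is a disk, on which the flow is generated by the smooth field $\partial_y$. Multiply this field by a smooth function $U\to[0,1]$ that equals $1$ outside a compact set and vanishes near a smooth closed disk $D\subset U$. The new time-one map is smooth on $U$, and it agrees with the old one outside a compact subset of $U$. Hence it is a smooth diffeomorphism of $N$. The flow on $\Lambda$ is unchanged.

\emph{Higher genus.} Let $d=2m-1$. The fundamental group of $N\setminus\inte D$ is free on two generators, whose commutator is the boundary loop. Let them act on $\Z/d\Z$ by $j\mapsto j+1$ and $j\mapsto-j$. Their commutator is a translation by $\pm2$, which is a $d$-cycle. The associated covering
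$$p:N'\to N\setminus\inte D$$
has one boundary component and Euler characteristic $-d$. So $N'$ has genus $m$.

The flow lifts to $N'$. The lift is stationary near the boundary, and its time-one map is smooth. Glue to $N'$ a compact surface of genus $n-m$ with one boundary component, on which the flow is declared stationary. We obtain a closed surface diffeomorphic to $S$, and a flow satisfying (1).

Put $\M=p^{-1}(\Lambda)$. The set $p^{-1}(U\setminus\inte D)$ is a half-open annulus, since $\partial N'$ is connected. This gives (3). If we cap $N'$ with a disk, then $\M$ is the complement of an open disk in a closed surface. Thus $\M$ is a decreasing intersection of connected compact sets, and it is connected.

Let $\M_1\subset\M$ be a minimal set of the time-one map. The function $z\mapsto\#(\M_1\cap p^{-1}(z))$ on $\Lambda$ is upper semicontinuous and invariant, so it is constant. Since $p$ is a finite covering, $\M_1$ is then open in $\M$. Hence $\M_1=\M$. In particular $\M$ is minimal for the flow, and it is locally homeomorphic to $\Lambda$. This gives (2).
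\end{proof}

\section{A semi-stable Denjoy circle.}\label{semi}

We now use the local form of the perturbation.

\begin{lema}\label{local}
There are a Denjoy homeomorphism $g$ whose gaps are the iterates of $\inte I$, and homeomorphisms $W,H$ of $\T\times\R$, such that:
\begin{enumerate}
\item $W$ is fibered, and $W(x,0)=(g(x),0)$;
\item $H$ is a smooth local diffeomorphism at every point with $y\neq0$, and $H=\id$ on $I\times\R$ and for $|y|\geq1$;
\item $f_*=HWH^{-1}$ is a smooth diffeomorphism. It is as close as we wish to $g_0\times\id$, and equal to it on $I\times\R$.
\end{enumerate}
\end{lema}

\begin{proof}
We repeat the proof of Theorem B for $g\times\id$. At stage $n$ we have an admissible $g_n$, a number $\eta_n>0$, and a smooth fibered diffeomorphism $W_n$ equal to $g_n\times\id$ for $|y|\leq\eta_n$. We start with $W_0=g_0\times\id$ and $\eta_0=1$.

In Proposition \ref{step}, use Proposition \ref{transit}(b) instead of (a), with a small $\eta<\eta_n$. Extend $C$ by $c_\sigma\times\id$, and put $W_{n+1}=W_nC$. Define $K$ from $k$ as before. It is $C^0$-small and supported in $|y|\leq\eta$, so it commutes with $W_n$. Hence $KW_{n+1}K^{-1}=W_n\circ KCK^{-1}$ is $C^\infty$-close to $W_n$. Choose $\eta_{n+1}\leq\eta_n/2$ such that $W_{n+1}=g_{n+1}\times\id$ for $|y|\leq\eta_{n+1}$.

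For $|y|\geq1$ all these maps are products of a circle map with the identity. So they converge just as on a compact surface. The limit $H$ equals $H_n$ for $|y|\geq\eta_n$. Every $C$ is the identity on $I\times\R$, and every $K$ is the identity on $(I\cup g_0(I))\times\R$. The three items follow.
\end{proof}

Put $Y=y\circ H^{-1}$ and $\Gamma=\{Y=0\}$. The function $Y$ is continuous and $f_*$-invariant. It is a smooth submersion off $\Gamma$, and also on $\inte I\times\R$.

We use an elementary fact. A smooth vector field on an open subset of a manifold can be multiplied by a positive smooth function so that it extends smoothly by zero. To see this, take a compactly supported partition of unity of the open set, and add its members with rapidly decreasing positive coefficients.

\begin{proof}[Proof of Theorem C]
By this fact there is a smooth vector field $Z$ that vanishes on $\Gamma$, satisfies $Z\cdot Y>0$ off $\Gamma$, and equals $\partial_y$ for $|y|\geq1$. Let $f=\exp(Z)\circ f_*$. Then $f=f_*$ on $\Gamma$, where it is conjugate to $g$. Each side of $\Gamma$ is invariant, and $Y\circ f>Y$ off $\Gamma$.

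If a half-orbit is bounded, then $Y$ is constant on its limit set, so this set lies in $\Gamma$. Together with the monotonicity of $Y$, this gives the stated behavior.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $X$ be the suspension field on the mapping torus of the restriction of $f_*$ to $\T\times[-2,2]$. Let $\Lambda$ be the suspension of $H(\Sigma\times\{0\})$, a Denjoy continuum. The function $Y$ is constant along $X$. It is a smooth submersion off $\Lambda$, because the other orbits with $Y=0$ pass through $\inte I\times\{0\}$.

By item 3 of Lemma \ref{local}, the straight-line homotopy from $g_0\times\id$ to $f_*$ is an isotopy. It is constant on $I\times\R$ and fibered for $|y|\geq1$. It identifies the mapping torus with $\T^2\times[-2,2]$. In this identification $Y$ is the last coordinate $z$ near the boundary, and also near $D\times[-2,2]$ for a disk $D$ in the suspension of $\inte I$.

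Choose a smooth field $Z$ that vanishes on $\Lambda$, satisfies $Z\cdot Y>0$ off $\Lambda$, and equals $\partial_z$ near the boundary and near $D\times[-2,2]$. Choose a smooth function $\beta$ that equals $1$ near $\Lambda$ and vanishes near these two sets. The field $\beta X+Z$ has no zeros, and $Y$ increases strictly along it off $\Lambda$. So $\Lambda$ is its only minimal set.

Some orbit that enters through the bottom never leaves. Otherwise the union of the entering orbits would be open and compact. It would then be the whole manifold, although it misses $\Lambda$.

Remove $\inte D\times[-2,2]$, and stack the result with its mirror image, with time reversed. We obtain a smooth field on $L\times[-2,6]$, where $L$ is a torus with one hole, with the following properties:
\begin{itemize}
\item it is vertical near the boundary;
\item an orbit that crosses it exits directly above its entry point;
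\item some entering orbit is trapped;
\item its minimal sets are two copies of $\Lambda$.
\end{itemize}

As shown in \cite{Sw}, $L\times[-2,6]$ embeds smoothly in any three-dimensional flow box with the vertical segments along flow lines. The embedding can send a given entry point to a given orbit of the box.

Take a smooth flow on $S^3$ with one repelling and one attracting closed orbit, all other orbits going from the first to the second. Insert one copy of our field across each closed orbit, so that this orbit becomes trapped. A forward orbit of the new flow either ends up in one of the copies, or follows an old orbit forever. In the second case it accumulates on a trapped orbit. Hence every orbit closure contains one of the four copies of $\Lambda$, and these are the only minimal sets.
\end{proof}

\section{Examples.}

We close by listing smooth examples for each case of the classification on a closed hyperbolic surface.

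\subsection{Type 1 minimal sets.}

Theorem A with $m=n$ gives a minimal set whose complement is one disk. Any connected finite covering of the torus with one hole can be used in its proof, with every boundary component capped by a disk. The lifted set is then the complement of finitely many disjoint open disks. It is connected, and therefore minimal by the same argument. Thus the construction can be carried out on every square-tiled surface.

\subsection{Type 2 minimal sets.}

Theorem A with $m<n$ gives case (2ii), for every possible genus $m$ of the part of the surface filled by the minimal set. For case (2i), one places an irrational rotation, or Handel's example \cite{Han}, in an essential annulus.

\subsection{Type 3 minimal sets.}

The restriction of the map of Theorem C to a large compact annulus extends to a diffeomorphism of any surface containing that annulus. This gives a minimal Cantor set on a semi-stable invariant curve, with no periodic orbit in a neighborhood of the curve.

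\begin{thebibliography}{99}

\bibitem{AK} D. Anosov and A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970).

\bibitem{BGH} P. Berger, N. Gourmelon and M. Helfter, Every diffeomorphism is a total renormalization of a close to identity map, \emph{Invent. Math.} 239 (2025).

\bibitem{De} A. Denjoy, Sur les courbes d\'efinies par les \'equations diff\'erentielles \`a la surface du tore, \emph{J. Math. Pures Appl.} 11 (1932).

\bibitem{Hall} G. R. Hall, Bifurcation of an attracting invariant circle: a Denjoy attractor, \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem{Han} M. Handel, A pathological area preserving $C^\infty$ diffeomorphism of the plane, \emph{Proc. Amer. Math. Soc.} 86 (1982).

\bibitem{Har} J. Harrison, $C^2$ counterexamples to the Seifert conjecture, \emph{Topology} 27 (1988).

\bibitem{JKP} T. J\"ager, F. Kwakkel and A. Passeggi, A classification of minimal sets of torus homeomorphisms, \emph{Math. Z.} 274 (2013).

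\bibitem{Ko} A. Koropecki, Aperiodic invariant continua for surface homeomorphisms, \emph{Math. Z.} 266 (2010).

\bibitem{Ku} K. Kuperberg, A smooth counterexample to the Seifert conjecture, \emph{Ann. of Math.} 140 (1994).

\bibitem{Kw} F. Kwakkel, Minimal sets of non-resonant torus homeomorphisms, \emph{Fund. Math.} 211 (2011).

\bibitem{Mc} P. McSwiggen, Diffeomorphisms of the torus with wandering domains, \emph{Proc. Amer. Math. Soc.} 117 (1993).

\bibitem{NS} A. Norton and D. Sullivan, Wandering domains and invariant conformal structures for mappings of the 2-torus, \emph{Ann. Acad. Sci. Fenn. Math.} 21 (1996).

\bibitem{PX} A. Passeggi and J. Xavier, A classification of minimal sets for surface homeomorphisms, arXiv:1208.1650.

\bibitem{Sc} A. J. Schwartz, A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds, \emph{Amer. J. Math.} 85 (1963).

\bibitem{Sw} P. Schweitzer, Counterexamples to the Seifert conjecture and opening closed leaves of foliations, \emph{Ann. of Math.} 100 (1974).

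\end{thebibliography}

\end{document}
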